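\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Ku}{\mathcal{K}u}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\Rot}{\mathsf R}
\newcommand{\Mut}{\mathsf L}
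\newcommand{\id}{\mathrm{id}}
\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gr}{Gr}

\title{Categorical Torelli theorem without rotation functors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F08; Secondary 14J45, 13D02}
\keywords{Categorical Torelli theorem, Kuznetsov component, Fano variety, singularity category, Gorenstein ring}

\begin{document}

\begin{abstract}
Consider the Fano varieties of dimension $n$ and index $r\le n/3$ whose fundamental divisor gives a projectively normal embedding. We prove that such a variety is determined, in this class, by its Kuznetsov component alone. No compatibility with the rotation functor is assumed, and there is no condition on the Picard rank or on the equations. The method also applies to singular varieties and in positive characteristic. The bound cannot be relaxed to $r\le n/2$: in every even dimension $n\ge4$ we construct non-isomorphic smooth intersections of three quadrics with equivalent Kuznetsov components.

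The Serre functor places two varieties with equivalent components in one projective space, with the same equations of low degree. If they are distinct, the self-duality of their free resolutions joins them by a pencil. The direction of this pencil forces the commutator of two null-homotopies on a point object to be nonzero, while the equivalence forces it to vanish.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{What does a Kuznetsov component remember?}
A smooth Fano variety can be reconstructed from its derived category \cite{BO01}. Part of this category is generated by a few line bundles and looks the same throughout a family. The \emph{categorical Torelli problem} is to decide whether the remaining part, the Kuznetsov component, is already enough.

Until recently the problem was studied one family at a time: through moduli of stable objects for cubic threefolds \cite{BMMS12}, through Jacobian rings for hypersurfaces \cite{HR19,Pir24,LZ25,LRZ,LZ26b}, and through branch divisors for cyclic covers \cite{DJR23,JM26}. A uniform theorem was then found by Lin and Zhang \cite{LZ26a}. They show that a smooth Fano $n$-fold of index $r\le n-2$ with very ample polarization is determined by its Kuznetsov component \emph{together with its rotation functor}. In index one this functor is a shift of the inverse Serre functor, so they obtain a large part of Perry's conjecture that $\cO_X^\perp$ determines $X$. They also report a closely related preprint of Ma.

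In higher index the rotation functor is only a root of the shifted inverse Serre functor, and an equivalence has no evident reason to preserve it. To our knowledge, it has so far been removed from the hypotheses only for particular families. In this paper we remove it for all projectively normal Fano varieties whose index is at most one third of the dimension.

\subsection{Kuznetsov components and rotation functors}
An ample line bundle $H$ on an integral projective variety $X$ is \emph{normally generated} if the ring $R=\bigoplus_{j\ge0}H^0(X,H^{\otimes j})$ is generated in degree one. We call $(X,H)$ an \emph{arithmetically Gorenstein Fano variety of type $(n,r)$} if, in addition, $\dim X=n\ge1$ and $R$ is Gorenstein with $\omega_R\simeq R(-r)$, $r\ge1$. For a smooth complex Fano variety with $-K_X=rH$, the Gorenstein condition is automatic.

The \emph{Kuznetsov component} is
\[
\Ku(X,H)=\langle\cO_X,\cO_X(1),\dots,\cO_X(r-1)\rangle^\perp\subset\Perf(X),\qquad\cO_X(1)=H.
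\]
Let $i$ be its inclusion, $\pi$ the left adjoint of $i$, and $T=(-)\otimes H$. The \emph{rotation functor} of \cite{Kuz19} is $\Rot_X=\pi Ti$. It satisfies $\Rot_X^r\simeq\mathsf S^{-1}[n]$, where $\mathsf S$ is the Serre functor of $\Ku(X,H)$. When $H$ is the fundamental divisor, so that $r$ is the index $i_X$, we write $\Ku(X)$.

\subsection{The categorical Torelli theorem without rotation functors}

\begin{theorem}[Categorical Torelli theorem]\label{thm:A}
Let $X$ and $Y$ be complex Fano varieties, smooth or with Gorenstein canonical singularities, whose fundamental divisors are normally generated. Assume that $3i_X\le\dim X$ and $3i_Y\le\dim Y$. If $\Ku(X)\simeq\Ku(Y)$, then $X\simeq Y$.
\end{theorem}

This follows from a more general statement: compatibility with one power of the rotation functor suffices, provided the exponent is not too large.

\begin{theorem}[Reconstruction from a power of the rotation]\label{thm:B}
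Let $(X,H_X)$ and $(Y,H_Y)$ be arithmetically Gorenstein Fano varieties of type $(n,r)$ over an algebraically closed field. Let $e\ge1$ satisfy $2e\le n-r$, and assume that $\Pic(X)$ and $\Pic(Y)$ have no nonzero $e$-torsion. If there is an equivalence $\Phi\colon\Ku(X,H_X)\simeq\Ku(Y,H_Y)$ with $\Phi\circ\Rot_X^e\simeq\Rot_Y^e\circ\Phi$, then $(X,H_X)\simeq(Y,H_Y)$. For $e=r$ every equivalence has this property.
\end{theorem}

Cubic fourfolds violate categorical Torelli \cite{Per21}, but they have $r=n-1$. One might therefore hope to drop the rotation functor in the whole range $r\le n-2$ of \cite[Theorem~1.1]{LZ26a}. Our third theorem shows that this is impossible.

\begin{theorem}[Failure in index $n-2$]\label{thm:C}
For every even $n\ge4$ there are smooth complete intersections of three quadrics $X,Y\subset\PP^{n+3}_\CC$ with $\Ku(X)\simeq\Ku(Y)$ and $X\not\simeq Y$.
\end{theorem}

\begin{remark}
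\leavevmode
\begin{enumerate}[label=(\alph*)]
\item For $n=4$ these varieties have index two. So the factor $3$ in Theorem~\ref{thm:A} cannot be replaced by $2$. In index two, the statement holds for $n\ge6$ and fails for $n=4$.
\item We do not settle the range $n/3<r\le n-3$. We also do not remove normal generation. For smooth complex varieties and $e=1$, the hypotheses of \cite{LZ26a} on the polarization are weaker than ours.
\item Theorem~\ref{thm:B} makes no assumption on the singularities. The torsion condition is empty for $e=1$, and holds for the varieties of Theorem~\ref{thm:A}.
\end{enumerate}
\end{remark}

\subsection{Consequences}

\begin{corollary}\label{cor:D}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{(Singular varieties of index one.)} Let $X,Y$ be arithmetically Gorenstein Fano varieties of type $(n,1)$, $n\ge3$, with arbitrary singularities and in any characteristic. If $\cO_X^\perp\simeq\cO_Y^\perp$, then $X\simeq Y$.
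\item \textup{(Singular hypersurfaces.)} Let $X,Y\subset\PP^{n+1}$ be integral hypersurfaces of degree $D$, in any characteristic, with $4\le D\le n+1$ and $D\nmid2(n+2)$. If $\Ku(X)\simeq\Ku(Y)$, then $X$ and $Y$ are projectively equivalent.
\item \textup{(Sections of homogeneous varieties.)} Let $M$ be a complex rational homogeneous variety with $-K_M=\iota H$. Let $X\subset M$ be a smooth complete intersection of divisors in $|d_1H|,\dots,|d_cH|$, and put $r=\iota-\sum d_j$. If $3\le3r\le\dim X$, then $\Ku(X,H)$ determines $(X,H)$ among the smooth arithmetically Gorenstein Fano varieties of the same type.
\end{enumerate}
\end{corollary}

For smooth complex varieties, (a) is contained in \cite{LZ26a} and (b) in \cite{LRZ,LZ26b}. Part (c) covers, for instance, every smooth Fano complete intersection in $\Gr(k,m)$ when $k(m-k)\ge3m$. Results for complete intersections in projective space, based on hybrid models, are announced in \cite{LZ26a}.

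\subsection{Outline of the proof and the new ingredients}
Put $\nu=n-r$. The proof of Theorem~\ref{thm:B} has three steps.

\emph{Step 1: equations of low degree.} Natural transformations $\id\to\Rot^j$ detect $R_j$ for $j\le\nu$. This is the kernel estimate of \cite{Pir24,LZ26a}. The equivalence only matches the degrees divisible by $e$. Since $2e\le\nu$, it matches the quadrics defining the $e$-th Veronese variety, a device also used for quartics in \cite{LZ26b}. Hence $X$ and $Y$ lie in one projective space and have the same equations up to a degree close to $\nu$.

\emph{Step 2: a pencil.} The equations of higher degree are not detected in this way. But if $X\ne Y$, we show that the two varieties move in a pencil on which all the common equations of low degree vanish.

\emph{Step 3: a secondary operation.} A form $p$ that vanishes on $Y$ but not at $x\in X$ acts null-homotopically on the point object of $x$. So does a form tangent to $X$ at $x$. The equivalence implies that the two null-homotopies commute. The pencil implies that they do not.

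Steps 2 and 3 contain the new ingredients.
\begin{enumerate}[label=(\roman*)]
\item \emph{Half of a Gorenstein resolution} (Theorem~\ref{thm:pencil}). Two arithmetically Gorenstein varieties with the same equations up to about half their regularity are divisors on a common variety satisfying these equations. Equations of the very highest degrees are classically known to force special geometry, as in the Enriques--Petri theorem and in \cite{Gre84,BBKT15}.
\item \emph{Commutators of null-homotopies} (Section~\ref{sec:comm}). These are the first obstructions to systems of higher homotopies in the sense of Shamash and Eisenbud \cite{Eis80}. They replace the noncommutative divisors of \cite{LZ26a}. The uniqueness of those divisors needs a vanishing statement in every weight, which the kernel estimate does not supply for large $e$. We only need weights $e$ and $2e$. We use neither smoothness nor projective biduality.
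\end{enumerate}

\subsection{Organization and logical structure}
Section~\ref{sec:prelim} sets up a model of the Kuznetsov component that is linear over $R$. Section~\ref{sec:range} contains the cohomological estimates. Sections~\ref{sec:comm} and~\ref{sec:pencil} treat the two ingredients above, and Section~\ref{sec:main} proves Theorems~\ref{thm:A} and~\ref{thm:B} and Corollary~\ref{cor:D}. Section~\ref{sec:quadrics} proves Theorem~\ref{thm:C} and is independent of the rest. Table~\ref{tab} summarizes the dependencies.

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
Result & Categorical input & Range & Proof\\
\midrule
Theorem~\ref{thm:A} & $\Ku(X)$ alone & $3r\le n$ & Theorem~\ref{thm:B}, Proposition~\ref{prop:embed}\\
Theorem~\ref{thm:B} & $\Ku(X,H)$ with $\Rot^e$ & $2e\le n-r$ & Sections~\ref{sec:range}--\ref{sec:main}\\
Theorem~\ref{thm:C} & $\Ku(X)$ alone & $r=n-2$ & Section~\ref{sec:quadrics}\\
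\bottomrule
\end{tabular}
\caption{The main results.}\label{tab}
\end{table}

\subsection*{Conventions}
The ground field $\kk$ is algebraically closed. As in \cite{LZ26a}, categories, equivalences and natural transformations are $\kk$-linear and dg enhanced. A graded complex $B$ has a cohomological degree and a \emph{weight}, and $H^i(B)_j$ denotes its cohomology in degree $i$ and weight $j$. Commutators carry the Koszul sign of the cohomological degree. We write $\PP(V)$ for the space of lines in $V$.

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:comm}, $(X,H)$ is an arithmetically Gorenstein Fano variety of type $(n,r)$. We put
\[
\nu=n-r,\qquad S=\Sym R_1,\qquad R=S/I_X,\qquad\cA_X=\Ku(X,H).
\]

\subsection{Rotation and Serre functors}
We have $H^i(X,\cO_X(j))=0$ for $i>0$ and $j>-r$, so $\cO_X,\dots,\cO_X(r-1)$ is an exceptional collection. Since $X$ is Gorenstein, $T^{-r}[n]$ is a Serre functor of $\Perf(X)$. Hence $\cA_X$ is admissible, with inverse Serre functor $\pi T^ri[-n]$.

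Let $\Mut_a(F)=\Cone(\RHom(\cO_X(a),F)\otimes\cO_X(a)\to F)$. Then $i\pi=\Mut_0\cdots\Mut_{r-1}$ and $T\Mut_a=\Mut_{a+1}T$. For $F\in\cA_X$ the object $F(1)$ is right orthogonal to $\cO_X(1),\dots,\cO_X(r-1)$, so $i\Rot=\Mut_0Ti$. Iterating, as in \cite[Section~2]{LZ26a}, gives
\begin{equation}\label{eq:rot}
i\Rot^j\pi\simeq\Mut_0\cdots\Mut_{j+r-1}T^j\quad(j\ge0),\qquad\Rot^r\simeq\pi T^ri\simeq\mathsf S^{-1}[n].
\end{equation}
In particular $\Rot$ is an autoequivalence.

\subsection{A model linear over the coordinate ring}
Consider bounded above complexes of finitely generated graded free $R$-modules with bounded cohomology. The maps with finitely many nonzero components form a dg ideal
\[
\Hom^{\mathrm f}(P,Q)=\bigcup_k\Hom(P,Q^{\ge-k})\subset\Hom(P,Q).
\]
Let $\cS(R)$ be the dg category with morphism complexes $\Hom/\Hom^{\mathrm f}$; compare \cite{AV07}. Every map from a perfect complex to $Q$ factors through some $Q^{\ge-k}$. So the maps $Q\to Q/Q^{\ge-k}$ are cofinal among the maps with perfect cone, and $\cS(R)$ is a model of the dg quotient $\Db(\mathrm{gr}\,R)/\Perf(\mathrm{gr}\,R)$. The twist $(1)$ is a strict automorphism of $\cS(R)$. For every object $P$,
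\[
B(P)=\bigoplus_{j\in\ZZ}\Hom_{\cS(R)}(P,P(j))
\]
is a graded dg algebra, and $R$ maps to its center.

Put $\Gamma_{\ge a}(F)=\bigoplus_{j\ge a}\RG(X,F(j))$. By Orlov's theorem \cite[Theorem~2.5 and its proof]{Orl09}, $\Gamma_{\ge1-r}$ induces an equivalence
\[
\Db(\mathrm{coh}\,X)/\langle\cO_X,\dots,\cO_X(r-1)\rangle\simeq\cS(R).
\]
It therefore identifies $\cA_X$ with a full subcategory $\cS_X\subset\cS(R)$, which we take closed under isomorphisms. For $F\in\cA_X$ we have $\Gamma_{\ge1-r}F=\Gamma_{\ge0}F=\Gamma_{\ge1}F$. The natural map $(\Gamma_{\ge1}F)(1)=\Gamma_{\ge0}(F(1))\to\Gamma_{\ge0}(\Rot F)$ has perfect cone. Thus
\begin{equation}\label{eq:model}
(\cA_X,\Rot)\simeq(\cS_X,(1)).
\end{equation}

\subsection{Point modules}
Let $x\in X$ be a smooth point, with homogeneous ideal $I_x\subset S$. Fix a linear form $t$ with $t(x)\ne0$, and put $L_x=S/I_x=\kk[t]$. Since $\cO_x$ is perfect and $\Gamma_{\ge1-r}(\cO_x)\simeq L_x(r-1)$, the minimal free resolution $P_x$ of $L_x$ over $R$ lies in $\cS_X$. We write
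\[
E_x=\bigoplus_j\Hom(P_x,P_x(j)),\qquad B_x=B(P_x)=E_x/E_x^{\mathrm f}.
\]

\section{The stable range}\label{sec:range}

\begin{lemma}\label{lem:point}
The map $\Ext^i_R(L_x,L_x)_j=H^i(E_x)_j\to H^i(B_x)_j$ is injective for $i+j\le\nu$ and bijective for $i+j\le\nu-1$. In particular:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $t^j\ne0$ in $H^0(B_x)$ for $0\le j\le\nu$;
\item $H^i(B_x)_j=0$ for $i<0$ and $i+j\le\nu-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $E_x^{\mathrm f}=P_x^\vee\otimes_RP_x$. The canonical modules of $R$ and $L_x$ are $R(-r)$ and $L_x(-1)$, so $P_x^\vee\simeq L_x(r-1)[-n]$. Hence
\[
H^i(E_x^{\mathrm f})_j=\Tor^R_{n-i}(L_x,L_x)_{j+r-1}.
\]
The module $P_x^{-k}$ is generated in weights at least $k$. So this group vanishes when $j+r-1<n-i$, that is, when $i+j\le\nu$. Now use the long exact sequence.
\end{proof}

Put $\cH_j=\RHom(\id_{\cA_X},\Rot^j)$. Through \eqref{eq:model}, multiplication defines maps $\theta_j\colon R_j\to H^0(\cH_j)$. For smooth complex $X$ the following estimate is \cite[Proposition~3.2]{LZ26a}. We adapt the argument to the present setting.

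\begin{proposition}\label{prop:kernel}
The map $\theta_j$ is injective for $0\le j\le\nu$. For $0\le j\le\nu-1$ it is bijective, and $\cH_j$ has no negative cohomology.
\end{proposition}

\begin{proof}
Let $0\ne f\in R_j$, and choose a smooth point $x$ with $f(x)\ne0$. Then $f$ acts on $L_x$ as a nonzero multiple of $t^j$. Injectivity follows from Lemma~\ref{lem:point}(1).

Since $\pi$ is a localization with right adjoint $i$, we have $\cH_j\simeq\RHom(\id_{\Perf(X)},i\Rot^j\pi)$. This complex can be computed with kernels on $X\times X$ \cite[Theorem~8.9]{Toe07}. Expand each mutation in \eqref{eq:rot} as a cone. The cone of $T^j\to i\Rot^j\pi$ becomes an iterated extension of kernels $U\otimes\cL[p]$. Here $1\le p\le j+r$, $\cL$ is a line bundle on $X\times X$, and $U$ is a tensor product of $p-1$ vector spaces $\RG(X,\cO_X(a))=R_a$ with $a>0$.

The diagonal has codimension $n$ in the Cohen--Macaulay scheme $X\times X$, so $\Ext^{<n}(\cO_\Delta,\cL)=0$. Therefore the cone of $\RHom(\cO_\Delta,\cO_\Delta(j))\to\cH_j$ has no cohomology below degree $n-j-r=\nu-j$. For $j\le\nu-1$ we conclude that $H^{<0}(\cH_j)=0$ and $\dim H^0(\cH_j)=\dim R_j$.
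\end{proof}

\section{Commutators of null-homotopies}\label{sec:comm}

\subsection{Definition}
Let $A$ be a commutative graded ring, placed in cohomological degree zero. Let $B$ be a graded dg $A$-algebra, so that $A$ maps to central cocycles. If $\eta,\zeta\in B^{-1}$ have differentials in the image of $A$, then $[\eta,\zeta]=\eta\zeta+\zeta\eta$ is a cocycle.

\begin{definition}
Homogeneous elements $f,g\in A$ are \emph{jointly null} in $B$ if there are $\eta,\zeta\in B^{-1}$, of the same weights as $f,g$, such that $d\eta=f$, $d\zeta=g$, and $[\eta,\zeta]$ is a coboundary.
\end{definition}

The class of $[\eta,\zeta]$ does not change when a coboundary is added to $\eta$ or $\zeta$, because $[du,\zeta]=d[u,\zeta]$.

\begin{lemma}\label{lem:inv}
Let $N$ be a graded dg $B$-module homotopy equivalent to $B$. Then $f,g$ are jointly null in $B$ if and only if they are jointly null in the graded dg algebra $\End_B(N)$.
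\end{lemma}

\begin{proof}
A quasi-isomorphism $B_1\to B_2$ of graded dg $A$-algebras preserves the property. It also reflects it, since every null-homotopy of an element of $A$ in $B_2$ lifts to $B_1$ up to a coboundary.

Let $C$ be the cone of a homotopy equivalence $B\to N$. The endomorphisms of $C$ preserving $N$ form a graded dg $A$-algebra. It surjects onto $\End_B(N)$ and onto $\End_B(B[1])\simeq B^{\mathrm{op}}$. The kernels are $\Hom_B(B[1],C)$ and $\Hom_B(C,N)$, which are acyclic. Finally, the property is the same for $B$ and $B^{\mathrm{op}}$.
\end{proof}

\subsection{Excess tangent directions}
Write $I_{X,\le b}$ for the equations of $X$ of degree at most $b$.

\begin{proposition}[Nonvanishing of the commutator]\label{prop:nonzero}
Let $x\in X$ be a smooth point and $b\ge1$. Suppose that the scheme defined by $I_{X,\le b}$ has Zariski tangent space of dimension greater than $n$ at $x$. Then there is a linear form $l\in I_x$ with the following property. For all $e\ge1$ with $2e\le\nu$, and all $m$ with $b<m\le b+e$, the elements $t^m$ and $t^{e-1}l$ are not jointly null in $B_x$.
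\end{proposition}

\begin{proof}
Write $L,P,E,B$ for $L_x,P_x,E_x,B_x$, and put $I=I_xR$. Let $\hat x\in R_1^\vee$ be the vector over $x$ with $t(\hat x)=1$. By hypothesis there is a vector $v\in R_1^\vee$, not tangent to the affine cone of $X$ at $\hat x$, such that $(\partial_vf)(\hat x)=0$ for all $f\in I_{X,\le b}$. Choose $l$ vanishing on the tangent space of the cone at $\hat x$, with $l(v)=1$.

\emph{Step 1: a derivation.} Since $l$ annihilates $L$, there is $h\in E^{-1}$ of weight one with $dh=l$. The $R$-linear derivation $\delta=[h,-]$ anticommutes with $d$, and it descends to $B$.

Let $Q$ be a graded $L$-module. Precomposition with $h$, with the Koszul sign, defines an operator $\delta$ on $\Hom_R(P,Q)$. The quasi-isomorphism $E\to\Hom_R(P,L)$ commutes with $\delta$, because $h$ has no component with values in $P^0$. Since $d(h(1))=l$, the induced map
\begin{equation}\label{eq:eval}
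\delta\colon\Hom_R(I,Q)=\Ext^1_R(L,Q)\longrightarrow\Hom_R(L,Q)=Q
\end{equation}
is evaluation at $l$.

The function $l/t$ vanishes to second order at $x$, so $t^kl\in I^2$ for some $k$. Every $R$-linear map $I\to L$ kills $I^2$, and hence kills $l$. Thus $\delta$ vanishes on $H^1(E)$. By Lemma~\ref{lem:point},
\begin{equation}\label{eq:deltazero}
\delta=0\quad\text{on }H^1(B)_j\text{ for }1+j\le\nu-1.
\end{equation}

\emph{Step 2: a truncated tangent vector.} For $f\in I_x$ of degree $j$, put
\[
\bar\psi(f)=(\partial_vf)(\hat x)\,t^{j-1}\in L/t^bL.
\]
This map is $S$-linear by the Leibniz rule. It kills $I_{X,j}$ for $j\le b$ by the choice of $v$, and for $j>b$ because the target vanishes in that weight. So it defines a class $\bar\psi\in\Ext^1_R(L,L/t^bL)$ of weight $-1$, and $\delta\bar\psi=1$ by \eqref{eq:eval}.

The element $t$ is a nonzerodivisor on $E$ and on $\Hom_R(P,L)$. Hence $E/t^bE\to\Hom_R(P,L/t^bL)$ is a quasi-isomorphism. Lifting $\bar\psi$, we find homogeneous $\psi,\chi,\beta,\gamma\in E$, with $\psi$ of degree $1$ and weight $-1$, such that
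\[
d\psi=t^b\chi,\qquad\delta\psi=1+t^b\beta+d\gamma.
\]
Applying $d$ and cancelling $t^b$ gives $d\chi=0$ and $\delta\chi=-d\beta$.

\emph{Step 3: the commutator.} Suppose that $\eta,\zeta\in B$ exhibit $t^m$ and $t^{e-1}l$ as jointly null. The cocycle $\zeta-t^{e-1}h$ is a coboundary, since $H^{-1}(B)_e=0$ by Lemma~\ref{lem:point}(2). Therefore
\begin{equation}\label{eq:killed}
t^{e-1}\,\delta\eta=0\quad\text{in }H^{-2}(B).
\end{equation}
The element $z=t^{m-b}\psi-\eta\chi$ is a cocycle of degree $1$ and weight $m-b-1$. We compute
\begin{align*}
\delta z&=t^{m-b}+t^m\beta+d(t^{m-b}\gamma)-(\delta\eta)\chi-\eta\,d\beta\\
&=t^{m-b}-(\delta\eta)\chi+d(\eta\beta+t^{m-b}\gamma).
\end{align*}
Since $m-b\le e\le\nu-1$, the left side is a coboundary by \eqref{eq:deltazero}. So $t^{m-b}=(\delta\eta)\chi$ in $H^0(B)$, and \eqref{eq:killed} gives $t^{m-b+e-1}=0$ there. But $m-b+e-1\le2e-1\le\nu$, which contradicts Lemma~\ref{lem:point}(1).
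\end{proof}

\section{Pencils of Gorenstein varieties}\label{sec:pencil}

This section is commutative algebra, and the integer $r$ may have either sign.

\begin{theorem}\label{thm:pencil}
Let $X\ne Y$ be integral subvarieties of $\PP^N$ of dimension $n$. Assume that their homogeneous coordinate rings $R,R'$ are Gorenstein, with canonical modules $R(-r),R'(-r)$, and put $\nu=n-r$. Suppose that $I_{X,\le b}=I_{Y,\le b}$ for some $b\ge1$ with $2b\ge\nu+2$. Then:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $R$ and $R'$ have the same graded Betti numbers, and so the same Hilbert function;
\item there is an irreducible variety $W\supset X\cup Y$ of dimension $n+1$ on which $I_{X,\le b}$ vanishes.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $S$ be the coordinate ring of $\PP^N$, and let $F,F'$ be the minimal free resolutions of $R,R'$ over $S$. A generator of $F_i$ of weight $i+\rho$ is said to lie in \emph{row} $\rho$. By minimality, the generators in rows at most $\rho$ span a subcomplex $F^{\le\rho}$. Every chain map of weight zero respects these subcomplexes. Put $q=b-1$.

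\emph{Step 1: the low rows.} The rings $R$ and $R'$ have a common quotient $\bar R=R/R_{>b}=R'/R'_{>b}$. The Koszul complex shows that $\Tor_i^S(M,\kk)_{i+\rho}$ only involves the weights $\rho-1,\rho,\rho+1$ of $M$. So $R\to\bar R$ induces isomorphisms on these groups for $\rho\le q$. By Nakayama's lemma, a lift $F\to\bar F$ to the minimal resolution of $\bar R$ restricts to an isomorphism $F^{\le\rho}\simeq\bar F^{\le\rho}$. The same holds for $F'$. We obtain isomorphisms of complexes
\begin{equation}\label{eq:low}
F^{\le\rho}\simeq F'^{\le\rho}\qquad(\rho\le q).
\end{equation}

\emph{Step 2: the high rows.} Put $G^*=\Hom_S(G,S(r-N-1))[N-n]$. The Gorenstein hypothesis gives $F\simeq F^*$ and $F'\simeq F'^*$. This duality exchanges the rows $\rho$ and $\nu+1-\rho$. Since $\nu-q\le q$, we get from \eqref{eq:low}
\[
F/F^{\le q}\simeq(F^{\le\nu-q})^*\simeq(F'^{\le\nu-q})^*\simeq F'/F'^{\le q}.
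\]
This proves (1).

\emph{Step 3: interpolation.} Choose splittings of the underlying graded modules. By the first two steps, $F$ and $F'$ are then the same graded module $F^{\le q}\oplus F/F^{\le q}$, with differentials
\[
d_0=\begin{pmatrix}d_-&\varphi_0\\0&d_+\end{pmatrix},\qquad d_1=\begin{pmatrix}d_-&\varphi_1\\0&d_+\end{pmatrix}.
\]
The equation $d_-\varphi+\varphi d_+=0$ is linear in $\varphi$. So $d_\lambda=(1-\lambda)d_0+\lambda d_1$ defines a complex of free $S[\lambda]$-modules. Its zeroth homology is a quotient $\mathcal R$ of $S[\lambda]$. It defines a subscheme $\cX\subset\PP^N\times\mathbb A^1$ with fibres $X$ and $Y$ over $0$ and $1$.

For $\lambda=0,1$, the group $\Tor_1^{\kk[\lambda]}(\mathcal R,\kk)$ is a quotient of the first homology of $F$ or $F'$, so it vanishes. Hence $\cX$ is flat over an open set $U\subset\mathbb A^1$ containing $0$ and $1$. Geometric integrality of the fibres is an open condition \cite[12.2.4]{EGA}. So the generic fibre is integral, and $\cX_U$ is integral of dimension $n+1$.

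Let $W$ be the closure of the image of $\cX_U$ in $\PP^N$. It is irreducible and contains the two distinct $n$-folds $X$ and $Y$, so $\dim W=n+1$. Finally, a form $f\in I_{X,\le b}$ equals $d_0(u)$ for some $u\in F_1$ of weight at most $q+1$. Then $u\in F^{\le q}$, so $f=d_\lambda(u)$, and $f$ vanishes on $W$.
\end{proof}

\section{Equivalences and the main theorems}\label{sec:main}

Let $X$ and $Y$ be arithmetically Gorenstein Fano varieties. We mark the data of $Y$ with a prime. Fix $e,e'\ge1$ with $2e\le\nu$ and $2e'\le\nu'$, and an equivalence
\[
\Phi\colon\cS_X\simeq\cS_Y\qquad\text{with}\qquad\Phi\circ(e)\simeq(e')\circ\Phi.
\]
Let $A=\bigoplus_kR_{ke}$ and $A'=\bigoplus_kR'_{ke'}$, both graded by $k$.

\subsection{The bimodule of the equivalence}

\begin{lemma}\label{lem:bimod}
There is a linear isomorphism $\alpha\colon A_1\to A'_1$ with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
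\item If $ke\le\nu$ and $ke'\le\nu'$, then $\Sym^k\alpha$ identifies the kernels of $\Sym^kA_1\to A_k$ and $\Sym^kA'_1\to A'_k$.
\item For $P\in\cS_X$ put $B=\bigoplus_kB(P)_{ke}$ and $B'=\bigoplus_kB(\Phi P)_{ke'}$. There are a cofibrant graded dg $B$--$B'$-bimodule $N$ and a cocycle $u\in N$ of degree and weight zero, such that multiplication with $u$ gives quasi-isomorphisms $B\to N\leftarrow B'$. For every $s\in A_1$, the bimodule endomorphism $s\otimes1-1\otimes\alpha(s)$ of $N$ is null-homotopic.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\sigma$ for both $(e)$ and $(e')$. Represent $\Phi$ by a cofibrant bimodule $M_0(Q,P)\simeq\Hom(Q,\Phi P)$, and put $M_k(Q,P)=M_0(\sigma^kQ,\sigma^kP)$. By hypothesis there is a quasi-isomorphism $M_0\to M_1$. Let $\phi\colon M_k\to M_{k+1}$ be its translates, and form the telescope
\[
M=\Cone\Bigl(1-\phi\colon\bigoplus_{k\in\ZZ}M_k\longrightarrow\bigoplus_{k\in\ZZ}M_k\Bigr).
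\]
The inclusion $M_0\to M$ is a quasi-isomorphism, and $M$ is strictly equivariant: $M(\sigma Q,\sigma P)=M(Q,P)$. If $K$ is another equivariant bimodule, equivariant maps $\bigoplus M_k\to K$ are the same as maps $M_0\to K$. So there is an exact sequence
\begin{equation}\label{eq:equiv}
H^{-1}\Hom(M_0,K)\longrightarrow H^0\Hom^{\mathrm{eq}}(M,K)\longrightarrow H^0\Hom(M_0,K).
\end{equation}

Put $M\{k\}(Q,P)=M(Q,\sigma^kP)=M(\sigma^{-k}Q,P)$. The ring $A\otimes A'$ acts on $\bigoplus_kM\{k\}$ by closed equivariant maps, with $A$ acting through $P$ and $A'$ through $Q$. As $\Phi$ is an equivalence, $\Hom(M_0,M\{k\})$ is quasi-isomorphic to both $\cH_{ke}$ and $\cH'_{ke'}$. Under these identifications the actions of $A_k$ and $A'_k$ become $\theta_{ke}$ and $\theta'_{ke'}$.

By Proposition~\ref{prop:kernel}, both maps are bijective for $k=1$. Put $\alpha=(\theta'_{e'})^{-1}\theta_e$. For $K=M\{1\}$, the same proposition kills the first group in \eqref{eq:equiv}. So $s\otimes1-1\otimes\alpha(s)$ is equivariantly null-homotopic on $M$. The same then holds for every homogeneous element of the ideal that these elements generate. For $p\in\Sym^kA_1$, this ideal contains $p\otimes1-1\otimes\alpha(p)$. The injectivity of $\theta_{ke}$ and $\theta'_{ke'}$ now gives (1).

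For (2), equivariance makes $\bigoplus_kM(\Phi P,\sigma^kP)$ a graded $B$--$B'$-bimodule, and equivariant homotopies induce bimodule homotopies on it. Let $u$ represent the identity of $\Phi P$. All the asserted properties pass to a cofibrant resolution $N$, since they can be tested in the derived category of bimodules.
\end{proof}

\subsection{A common embedding}

\begin{proposition}\label{prop:embed}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item There is a line bundle $\cL$ on $Y$ with $\cL^{\otimes e}\simeq H_Y^{\otimes e'}$.
\item Assume that $(n,r,e)=(n',r',e')$ and that the Picard groups have no nonzero $e$-torsion. Then we can write $R=S/I_X$ and $R'=S/I_Y$, with $S=\Sym R_1$, so that $\alpha$ is induced by the identity of $S_e$. Moreover $I_{X,\le a}=I_{Y,\le a}$ for $a=e\lfloor\nu/e\rfloor$.
\end{enumerate}
\end{proposition}

\begin{proof}
The surjection $S_e\to A_1\xrightarrow{\alpha}A'_1$ embeds $Y$ in $\PP(S_e^\vee)$. The Veronese variety $\PP(R_1^\vee)\subset\PP(S_e^\vee)$ is cut out by the kernel of $\Sym^2S_e\to S_{2e}$. These quadrics vanish in $A_2$, hence in $A'_2$ by Lemma~\ref{lem:bimod}(1). So $Y$ lies in $\PP(R_1^\vee)$, and $\cL=\cO(1)|_Y$ proves (1). If a linear form $l$ vanishes on $Y$, then $\alpha(l^e)=0$, so $l=0$. Thus $R_1\to H^0(Y,\cL)$ is injective.

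In the situation of (2) we have $\cL\simeq H_Y$. After rescaling, the $e$-th power of this isomorphism is the one found in (1). We get $\dim R_1\le\dim R'_1$, and equality by symmetry. This gives the presentation of $R'$. Lemma~\ref{lem:bimod}(1) with $k=a/e$ gives $I_{X,a}=I_{Y,a}$. Multiplying by powers of a linear form gives equality in the lower degrees, since both ideals are prime and contain no nonzero linear form.
\end{proof}

\subsection{Vanishing of the commutator}

\begin{proposition}\label{prop:zero}
In the situation of Proposition~\ref{prop:embed}\textup{(2)}, let $x\in X$ be a smooth point. Let $f,g\in I_x+I_Y$ be homogeneous, of positive degrees divisible by $e$. Then $f$ and $g$ are jointly null in $B_x$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:bimod}(2) to $P_x$. The bimodule $N$ is cofibrant as a left $B$-module, so $B\to N$ is a homotopy equivalence. Put $E=\End_B(N)$. By Lemma~\ref{lem:inv} it suffices to show that $f,g$ are jointly null in $E$.

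The ring $A\otimes A'$ maps to the cocycles of $E$. Consider its elements
\begin{equation}\label{eq:gens}
s\otimes1-1\otimes s\quad(s\in S_e),\qquad1\otimes s\quad(s\in I_{x,e}).
\end{equation}
We claim that each has a null-homotopy in $E$ that commutes with $A\otimes A'$. For the first kind, take a bimodule homotopy. For the second kind, $s$ annihilates $L_x$, so it is a coboundary in $B$. Hence $su$ and $us$ are coboundaries in $N$, and $s=dw$ for some $w\in B'$. Right multiplication by $w$, with the Koszul sign, is the required homotopy.

The ideal generated by \eqref{eq:gens} contains $f\otimes1$ and $g\otimes1$. Indeed, modulo the first kind we have $f\otimes1\equiv1\otimes f$, and the image of $f$ in $A'$ lies in the ideal generated by $I_{x,e}$. So we can write
\[
f\otimes1=\sum a_i\,dh_i,\qquad g\otimes1=\sum b_j\,dh_j,
\]
where the $a_i,b_j\in A\otimes A'$ are homogeneous and the $h_i$ are homotopies as in the claim. Put $\eta=\sum a_ih_i$ and $\zeta=\sum b_jh_j$. Then $d\eta=f$, $d\zeta=g$, and
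\[
[\eta,\zeta]=\sum a_ib_j[h_i,h_j].
\]
Each $[h_i,h_j]$ is a cocycle, because $dh_i$ commutes with $h_j$. Its class lies in a group isomorphic to $H^{-2}(B_x)_{2e}$. This group vanishes by Lemma~\ref{lem:point}(2), as $2e-2\le\nu-1$. So $[\eta,\zeta]$ is a coboundary.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Embed $X$ and $Y$ in $\PP(R_1^\vee)$ by Proposition~\ref{prop:embed}, and suppose that $X\ne Y$. Let $b$ be the largest integer with $I_{X,\le b}=I_{Y,\le b}$. Then $b\ge a\ge2e$, so
\[
2b\ge a+2e\ge a+e+1\ge\nu+2,
\]
and Theorem~\ref{thm:pencil} applies. By its first part, the distinct spaces $I_{X,b+1}$ and $I_{Y,b+1}$ have the same dimension. Choose $p\in I_{Y,b+1}\setminus I_X$ and a smooth point $x\in X$ with $p(x)\ne0$. Let $m$ be the multiple of $e$ with $b<m\le b+e$.

The scheme defined by $I_{X,\le b}$ contains the $(n+1)$-fold $W$, which passes through $x$. So Proposition~\ref{prop:nonzero} gives $l\in I_x$ such that $t^m$ and $t^{e-1}l$ are not jointly null in $B_x$.

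On the other hand, $t^m$ is congruent modulo $I_x$ to a scalar multiple of $t^{m-b-1}p\in I_Y$. So both elements lie in $I_x+I_Y$, and they are jointly null by Proposition~\ref{prop:zero}. This contradiction shows that $X=Y$. The last sentence of the theorem follows from \eqref{eq:rot}, since equivalences commute with Serre functors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put $r=i_X$ and $r'=i_Y$. Kawamata--Viehweg vanishing and Serre duality give $H^i(X,\cO_X(j))=0$ for $0<i<n$ and all $j$. So $R$ is Cohen--Macaulay, with canonical module $\bigoplus_jH^0(X,\omega_X(j))=R(-r)$. The group $\Pic(X)$ is free of finite rank \cite[Proposition~2.1.2]{IP99}. The same holds for $Y$.

We have $2r\le\nu$, and so $r\le\nu-1$. By \eqref{eq:rot} and Proposition~\ref{prop:kernel},
\[
n=\min\{p:\Hom(\id,\mathsf S^{-1}[p])\ne0\}.
\]
Hence $n=n'$, and the equivalence carries $\Rot_X^r$ to $\Rot_Y^{r'}$. Proposition~\ref{prop:embed}(1) with $(e,e')=(r,r')$ shows that $-K_Y$ is divisible by $r$. Thus $r\mid r'$, and $r=r'$ by symmetry. Now apply Theorem~\ref{thm:B} with $e=r$.
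\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Part (a) is Theorem~\ref{thm:B} with $e=r=1$.

For (b), we have $r=n+2-D$ and $\nu=D-2$. Since $n\ge3$, the Picard groups are $\ZZ$ by the Grothendieck--Lefschetz theorem. The category $\cS(R)$ is equivalent to that of graded matrix factorizations \cite{Orl09}, so $\Rot^D\simeq[2]$. Together with \eqref{eq:rot}, this shows that every equivalence commutes with $\Rot^e$ for $e=\gcd(r,D)$, as observed in \cite{LZ25,LRZ}. The hypothesis $D\nmid2(n+2)$ means $D\ge3e$. Since also $D\ge4$, we get $2e\le D-2$, and Theorem~\ref{thm:B} applies.

For (c), the section ring of $(M,H)$ is generated in degree one, because its graded pieces are irreducible representations. It is Gorenstein, as in the proof of Theorem~\ref{thm:A}. The section ring of $X$ is its quotient by a regular sequence. So $X$ is arithmetically Gorenstein, and Theorem~\ref{thm:B} applies with $e=r$.
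\end{proof}

\section{Intersections of three quadrics}\label{sec:quadrics}

In this section $\kk=\CC$ and $n+4=2k$ with $k\ge4$. We construct two nets of quadrics with the same discriminant curve and the same Brauer class. The construction rests on a known phenomenon: extra divisor classes on a double plane give two-torsion points of the branch curve with trivial Brauer class \cite{IOOV}.

\begin{lemma}\label{lem:curve}
Fix a smooth plane conic $\{Q=0\}$. Let $U$ and $G$ be general forms of degrees $k$ and $2k-2$, and put $F=U^2-QG$, $C=\{F=0\}$ and $Z=\{U=Q=0\}$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The curve $C$ is smooth and has no nontrivial projective automorphism.
\item The line bundle $\epsilon=\cO_C(Z)(-1)$ has order two.
\item There is a theta characteristic $\vartheta$ on $C$ with $h^0(\vartheta)=h^0(\vartheta\otimes\epsilon)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
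(1) The curve is smooth outside $Z$ by Bertini's theorem, and along $Z$ because $G$ does not vanish there. The forms $F$ are those whose restriction to the conic is a square. They form an irreducible family of codimension $2k$.

A nontrivial projective automorphism of a smooth curve of degree $2k$ has finite order. In suitable coordinates it is diagonal, with different eigenvalues on $x_0$ and $x_1$. For fixed $j$, consecutive monomials $x_0^ix_1^{j-i}x_2^{2k-j}$ have different eigenvalues. So every eigenspace has codimension at least $\sum_{j=0}^{2k}\lfloor(j+1)/2\rfloor=k(k+1)$. Coordinate triangles depend on six parameters, and $k(k+1)-6>2k$. This proves (1).

(2) The conic cuts out $2Z$ on $C$, so $\epsilon^{\otimes2}$ is trivial. The $2k$ points of $Z$ lie on a smooth conic and are not collinear, so $\epsilon$ is nontrivial.

(3) Let $\varpi\colon\tilde C\to C$ be the \'etale double cover defined by $\epsilon$. Let $P^+$ be the variety of line bundles on $\tilde C$ with norm $\omega_C$ and even $h^0$. By \cite{Mum74}, it is a torsor under the Prym variety, and the effective bundles in it form a principal theta divisor $\Xi$. The covering involution preserves $P^+$ and $\Xi$, and acts as $-1$ on the Prym variety. Take a fixed point as origin. Then $\Xi$ is symmetric, and the fixed points are the two-torsion points.

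Not all two-torsion points lie on $\Xi$. Indeed, the pullbacks under multiplication by two of the translates of $\Xi$ by these points span $|4\Xi|$, which has no base point at the origin. So $P^+$ contains an invariant line bundle without sections. It has the form $\varpi^*\vartheta$, and taking norms gives $\vartheta^{\otimes2}\simeq\omega_C$. Finally $h^0(\vartheta)+h^0(\vartheta\otimes\epsilon)=h^0(\varpi^*\vartheta)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Put $\vartheta'=\vartheta\otimes\epsilon$. A theta characteristic without sections on a smooth plane curve has a resolution
\[
0\longrightarrow\cO_{\PP^2}(-2)^{2k}\xrightarrow{\ q\ }\cO_{\PP^2}(-1)^{2k}\longrightarrow\vartheta\longrightarrow0
\]
with $q$ symmetric and $\det q=F$ \cite[Proposition~4.2]{Bea00}. Let $q'$ correspond to $\vartheta'$, and let $X,Y\subset\PP^{2k-1}$ be the base loci of the two nets.

Suppose that the three quadrics of the first net had dependent differentials at some $v\in X$. Then $q(p)v=0$ for some $p\in C$. The adjugate of $q(p)$ is a multiple of $vv^{\mathsf T}$, so $dF$ would vanish at $p$. Hence $X$ is a smooth complete intersection of dimension $n$, and so is $Y$.

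An isomorphism $X\simeq Y$ would be projective and would identify the nets. It would therefore induce a projective automorphism of $C$ carrying $\vartheta$ to $\vartheta'$. Lemma~\ref{lem:curve} excludes this.

Let $\Sigma\to\PP^2$ be the double cover branched along $C$. By \cite[Theorem~5.5 and Proposition~3.13]{Kuz08}, $\Ku(X)$ is the derived category of modules over an Azumaya algebra on $\Sigma$, namely the even Clifford algebra of $q$. The same holds for $Y$. Since $\Sigma$ is smooth, it remains to compare the two classes in $\Br(\CC(\Sigma))$.

Dehomogenize on an affine chart $\mathbb A^2$, with function field $K$, so that $\CC(\Sigma)=K(\sqrt F)$. Diagonalize $q\simeq\langle a_1,\dots,a_{2k}\rangle$ over $K$. As $-1$ is a square, the class of the full Clifford algebra is $c(q)=\sum_{i<j}(a_i,a_j)$. Its restriction to $K(\sqrt F)$ is the class of the even Clifford algebra \cite[Chapter~V]{Lam05}.

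The class $c(q)$ is unramified on $\mathbb A^2\setminus C$. Let $\Delta$ be a principal minor of size $2k-1$ that does not vanish on $C$. At the generic point of $C$ we can take $a_1,\dots,a_{2k-1}$ to be units with product $\Delta$ up to squares, and $a_{2k}$ to be a uniformizer. So the residue of $c(q)$ along $C$ is $\Delta$. On $C$ the adjugate of $q$ is symmetric of rank one and factors through $\vartheta(1)$. Hence $\Delta|_C$ is the square of a section of $\vartheta(1)$.

The same applies to a minor $\Delta'$ of $q'$. So the divisor of $\Delta/\Delta'$ on $C$ is twice a divisor of class $\epsilon$. The divisor of the dehomogenized form $Q$ has the same property. Therefore $\Delta/\Delta'$ and $Q$ agree modulo squares in $\CC(C)$.

The quaternion algebra $(Q,F)$ has residue $Q$ along $C$. Along the conic its residue is $F=U^2$, which is trivial. Thus $c(q)-c(q')-(Q,F)$ is unramified on $\mathbb A^2$. By purity it lies in $\Br(\mathbb A^2)=0$. Since $(Q,F)$ splits over $K(\sqrt F)$, the two Azumaya algebras on $\Sigma$ are Morita equivalent, and $\Ku(X)\simeq\Ku(Y)$.
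\end{proof}

\begin{thebibliography}{BMMS12}

\bibitem[AV07]{AV07} L.~Avramov and O.~Veliche, \emph{Stable cohomology over local rings}, Adv. Math. \textbf{213} (2007).

\bibitem[Bea00]{Bea00} A.~Beauville, \emph{Determinantal hypersurfaces}, Michigan Math. J. \textbf{48} (2000).

\bibitem[BMMS12]{BMMS12} M.~Bernardara, E.~Macr\`\i, S.~Mehrotra and P.~Stellari, \emph{A categorical invariant for cubic threefolds}, Adv. Math. \textbf{229} (2012).

\bibitem[BO01]{BO01} A.~Bondal and D.~Orlov, \emph{Reconstruction of a variety from the derived category and groups of autoequivalences}, Compositio Math. \textbf{125} (2001).

\bibitem[BBKT15]{BBKT15} W.~Buczy\'nska, J.~Buczy\'nski, J.~Kleppe and Z.~Teitler, \emph{Apolarity and direct sum decomposability of polynomials}, Michigan Math. J. \textbf{64} (2015).

\bibitem[DJR23]{DJR23} H.~Dell, A.~Jacovskis and F.~Rota, \emph{Cyclic covers: Hodge theory and categorical Torelli theorems}, arXiv:2310.13651.

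\bibitem[Eis80]{Eis80} D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. \textbf{260} (1980).

\bibitem[Gre84]{Gre84} M.~Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. \textbf{19} (1984).

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

\bibitem[HR19]{HR19} D.~Huybrechts and J.~V.~Rennemo, \emph{Hochschild cohomology versus the Jacobian ring and the Torelli theorem for cubic fourfolds}, Algebr. Geom. \textbf{6} (2019).

\bibitem[IOOV]{IOOV} C.~Ingalls, A.~Obus, E.~Ozman and B.~Viray, \emph{Unramified Brauer classes on cyclic covers of the projective plane}, arXiv:1310.8005.

\bibitem[IP99]{IP99} V.~Iskovskikh and Yu.~Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. \textbf{47}, Springer, 1999.

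\bibitem[JM26]{JM26} A.~Jacovskis and R.~Meinsma, \emph{Categorical Torelli theorems for higher Picard rank Fano double covers}, arXiv:2604.12453.

\bibitem[Kuz08]{Kuz08} A.~Kuznetsov, \emph{Derived categories of quadric fibrations and intersections of quadrics}, Adv. Math. \textbf{218} (2008).

\bibitem[Kuz19]{Kuz19} A.~Kuznetsov, \emph{Calabi--Yau and fractional Calabi--Yau categories}, J. Reine Angew. Math. \textbf{753} (2019).

\bibitem[Lam05]{Lam05} T.~Y.~Lam, \emph{Introduction to quadratic forms over fields}, Amer. Math. Soc., 2005.

\bibitem[LRZ]{LRZ} X.~Lin, J.~V.~Rennemo and S.~Zhang, \emph{IVHS via Kuznetsov components and categorical Torelli theorems for weighted hypersurfaces}, arXiv preprint, 2024.

\bibitem[LZ25]{LZ25} X.~Lin and S.~Zhang, \emph{Serre algebra, matrix factorizations and categorical Torelli theorem for hypersurfaces}, Math. Ann. \textbf{391} (2025).

\bibitem[LZ26a]{LZ26a} X.~Lin and S.~Zhang, \emph{Categorical Torelli theorem for smooth Fano varieties}, arXiv preprint, October 2026.

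\bibitem[LZ26b]{LZ26b} X.~Lin and S.~Zhang, \emph{Categorical Torelli and Fourier--Mukai partners of hypersurfaces}, arXiv:2611.05915.

\bibitem[Mum74]{Mum74} D.~Mumford, \emph{Prym varieties I}, in: Contributions to analysis, Academic Press, 1974.

\bibitem[Orl09]{Orl09} D.~Orlov, \emph{Derived categories of coherent sheaves and triangulated categories of singularities}, Progr. Math. \textbf{270} (2009); numbering as in arXiv:math/0503632.

\bibitem[Per21]{Per21} L.~Pertusi, \emph{Fourier--Mukai partners for very general special cubic fourfolds}, Math. Res. Lett. \textbf{28} (2021).

\bibitem[Pir24]{Pir24} D.~Pirozhkov, \emph{Categorical Torelli theorem for hypersurfaces}, arXiv:2208.13604.

\bibitem[To\"e07]{Toe07} B.~To\"en, \emph{The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. \textbf{167} (2007).

\end{thebibliography}

\end{document}
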